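\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\CM}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\la}{\lambda}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

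\title{Surjectivity of the real Wronski map on the Grassmannian $\Gr(p,m+p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gr(p,m+p)$ be the Grassmannian of $p$-dimensional spaces of polynomials of degree less
than $m+p$. Eremenko and Gabrielov showed that the Wronski map is surjective on real points when
$m+p$ is odd, and is not surjective when $m$ and $p$ are both even. In this paper we prove that
it is surjective in the remaining case, when $m$ and $p$ are both odd. We bound the number of
real points in a fiber from below by the number of Jordan blocks of size one of an involution
acting on a Specht module in characteristic two. We then show that this number is positive
whenever $m$ or $p$ is odd.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

\subsection{}
Let $m,p\geq 2$ be integers and put $n=mp$. Let $\Gr(p,m+p)$ be the Grassmannian of
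$p$-dimensional spaces of polynomials of degree less than $m+p$. The Wronskian of a basis of such
a space is a nonzero polynomial of degree at most $n$, well defined up to a scalar. This defines
the \emph{Wronski map} $\Wr:\Gr(p,m+p)\to\PP^{n}$. It is finite, and its degree $d(m,p)$ is the
number of standard tableaux of the rectangular shape $\la=(m^{p})$ \cite{EH}. For a nonzero real
polynomial $g$ of degree at most $n$, let $N(g)$ be the number of real points of $\Wr^{-1}(g)$,
counted with multiplicity. Mukhin, Tarasov and Varchenko \cite{MTV1} proved the conjecture of
B.~and M.~Shapiro that $N(g)=d(m,p)$ if all roots of $g$ are real.

When $g$ has nonreal roots, the first question is whether $N(g)$ is positive. Eremenko and
Gabrielov \cite{EG1} computed the topological degree of the real Wronski map. It is nonzero
exactly when $m+p$ is odd, so in that case the map is surjective. When $m$ and $p$ are both even
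they found a real polynomial with $N(g)=0$ \cite{EG2}. The case where $m$ and $p$ are both odd was
left open (see the introduction of \cite{HSZ}).

Two further methods give partial answers. Hein, Sottile and Zelenko \cite{HSZ} proved that
$N(g)\equiv d(m,m)\pmod 4$ if $m=p\geq3$. This settles $m=p=3$, where the degree is $42$, but not
$m=p=5$, where it is $701149020$. Mukhin and Tarasov \cite{MT} proved that
$N(g)\geq|\chi^{\la}(\sigma_{j})|$. Here $j$ is the number of conjugate pairs of nonreal roots of
$g$, the permutation $\sigma_{j}\in\Sym_{n}$ is a product of $j$ disjoint transpositions, and
$\chi^{\la}$ is the irreducible character labeled by $\la$. This settles individual cases such as
$\Gr(3,8)$. Levinson and Purbhoo \cite{LP} realized $\chi^{\la}(\sigma_{j})$ as a topological
degree, and Brazelton and Levinson \cite{BL} recently extended that degree to other fields.
However, when $m=p$ the partition $\la$ is self-conjugate, and the character vanishes for every
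odd $j$.

Our goal is to settle the problem by replacing the character with an invariant from modular
representation theory. Let $S(m,p)$ be the Specht module of shape $\la$ over $\F_{2}$. The
operator $1+\sigma_{j}$ on $S(m,p)$ has square zero, and we set
\[
b_{j}(m,p)=\dim\bigl(\ker(1+\sigma_{j})/\im(1+\sigma_{j})\bigr).
\]
This number is symmetric in $m$ and $p$. We will prove that for all $m$ and $p$
\begin{equation}\label{E:bound}
N(g)\geq b_{j}(m,p)\geq|\chi^{\la}(\sigma_{j})|,
\end{equation}
and that for odd $m$, all $p$ and all $j$
\begin{equation}\label{E:positive}
b_{j}(m,p)\geq d(\lceil m/3\rceil-1,\,p)\geq1,
\end{equation}
where $d(0,p)=1$. Consequently, \emph{the real Wronski map is surjective if and only if $m$ and
$p$ are not both even}. For odd $m=p$ every real fiber has at least $d(m,m)^{1/3-o(1)}$ real
points, counted with multiplicity.

The proof of \eqref{E:bound} is Morse theoretic. The Bethe ansatz describes generic fibers of
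$\Wr$ as critical points of a master function \cite{MTV1,MTV2}. We use a different function,
which comes from Wilson's description of the Calogero--Moser space \cite{Wi} and satisfies a
Palais--Smale condition. Its Morse homology turns out to be a Specht module, and
\eqref{E:bound} is then the inequality of Smith theory for complex conjugation. The method of
obtaining Hecke algebra monodromy from critical points of linear functions on orbits goes back to
Grinberg \cite{Gr}. The labeling of a fiber by tableaux when the roots are widely separated also
appears in \cite{EG1,LP}.

We now outline the contents. Section~\ref{S:prelim} fixes notation and states the results we use
on Gaudin operators and the Calogero--Moser space. In Section~\ref{S:orbit} we construct the Morse
function and prove the compactness estimate. This gives, in Section~\ref{S:morse}, a filtered
local system on the space of polynomials with distinct roots. Its monodromy is determined in
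Section~\ref{S:monodromy}, and \eqref{E:bound} is deduced in Section~\ref{S:real}. Finally, in
Section~\ref{S:specht} we prove \eqref{E:positive} by writing down explicit invariants.

\section{Preliminaries}\label{S:prelim}

\subsection{Spaces of Polynomials}
Let $B$ be the space of monic complex polynomials of degree $n$ with distinct roots. Let
$\widetilde B\subset\C^{n}$ be the set of points with distinct coordinates, and for
$z\in\widetilde B$ put $g_{z}=\prod_{a}(x-z_{a})$. We write $\Sigma\subset B$ for the set of
polynomials whose fiber under $\Wr$ has fewer than $d(m,p)$ points. It is a proper algebraic
subset, and $\Wr$ is \'etale over $B\setminus\Sigma$.

\subsection{Specht Modules}\label{SS:specht}
Take $n$ vector variables, each with $p$ coordinates, and write $[y_{1},\dots,y_{p}]$ for the
determinant of $p$ of them. Over $\F_{2}$ this is symmetric in its arguments. Let $S(m,p)$ be the
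$\F_{2}$-span of the products of $m$ determinants in which each variable is used once. The
monomials in such a product correspond to tabloids of shape $\la$, and the product is a
polytabloid. Thus $S(m,p)$ is the Specht module, of dimension $d(m,p)$. We put $S(0,p)=\F_{2}$.
The modules $S(m,p)$ and $S(p,m)$ are dual \cite[Theorem 8.15]{Ja}, so
\begin{equation}\label{E:bj}
b_{j}(m,p)=d(m,p)-2\rk(1+\sigma_{j})=b_{j}(p,m).
\end{equation}

\subsection{Gaudin Operators}\label{SS:gaudin}
For a partition $\nu$ of $n$, let $W_{\nu}$ be the corresponding irreducible unitary
representation of $\Sym_{n}$. The \emph{content} of a box $a$ is $c_{a}=\col(a)-\row(a)$. The sum
$c(\nu)$ of the contents of the boxes of $\nu$ is strictly increasing for the dominance order. For
a standard tableau $T$, let $c_{T}(k)$ be the content of the box containing $k$. The numbers
$c_{T}(1),\dots,c_{T}(k)$ determine the positions of $1,\dots,k$.

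Let $J_{k}=\sum_{l<k}(l\;k)$ be the Jucys--Murphy elements. The space $W_{\nu}$ has an orthonormal
basis $\be_{T}$, indexed by standard tableaux, with $J_{k}\be_{T}=c_{T}(k)\be_{T}$. If exchanging
$k$ and $k+1$ in $T$ gives a standard tableau $T'$, then $r=c_{T}(k+1)-c_{T}(k)$ satisfies
$|r|\geq2$, and
\begin{equation}\label{E:young}
(k\;\,k{+}1)\,\be_{T}=r^{-1}\be_{T}+\sqrt{1-r^{-2}}\;\be_{T'}.
\end{equation}
See \cite{OV} for these facts. For $z\in\widetilde B$ the \emph{Gaudin operators}
\[
H_{a}(z)=\sum_{b\neq a}\frac{(a\;b)}{z_{a}-z_{b}}
\]
commute with each other. If all ratios $z_{k}/z_{k+1}$ tend to $0$, then $z_{k}H_{k}(z)$ tends to
$J_{k}$.

\subsection{The Calogero--Moser Space}\label{SS:CM}
Let $G=GL_{n}(\C)$ act on $E=\gl_{n}\oplus\C^{n}$ in the natural way. We write points of $E$ as
$e=(Z,v)$ and points of $E^{*}$ as $\xi=(X,w)$, where $w$ is a row vector and
$\xi(e)=\tr(XZ)+wv$. Consider the equation
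\begin{equation}\label{E:CM}
[Z,X]+vw=1.
\end{equation}
It says that $\xi(\alpha e)=\tr\alpha$ for all $\alpha\in\gl_{n}$. The group $G$ acts freely on the
solutions, which form a principal bundle over the Calogero--Moser space $\CM$ \cite{Wi}. A point
of $\CM$ at which $X$ has characteristic polynomial $g_{z}$ has a unique representative with
$X=\diag(z)$ and $w=(1,\dots,1)$. Then $v=(1,\dots,1)^{t}$ and $Z_{ab}=1/(z_{a}-z_{b})$ for
$a\neq b$, and the point is determined by the diagonal entries $\eta_{a}=Z_{aa}$.

The next result is due to Wilson \cite[Section 6]{Wi} and to Mukhin, Tarasov and Varchenko
\cite[Theorems 1.2 and 1.5, Lemma 1.4]{MTV2}.

\begin{theorem}\label{T:CM}
The locus in $\CM$ where $Z$ is nilpotent is the disjoint union of smooth, irreducible, closed
subvarieties $\CM_{\nu}$ of dimension $n$, one for each partition $\nu$ of $n$. They have the
following properties.
\begin{itemize}
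\item[(a)] The characteristic polynomial of $X$ defines a finite map from $\CM_{\nu}$ to the space
of monic polynomials of degree $n$.
\item[(b)] The points of $\CM_{\nu}$ over $g_{z}\in B$ are those for which
$(\eta_{1},\dots,\eta_{n})$ is a joint eigenvalue of $H_{1}(z),\dots,H_{n}(z)$ on $W_{\nu}$.
\item[(c)] The variety $\CM_{\la}$ is isomorphic to the cell in $\Gr(p,m+p)$ on which the Wronskian
has degree $n$. This isomorphism identifies the map in (a) with $\Wr$.
\end{itemize}
\end{theorem}

In \cite{MTV2} the cell consists of $n$-dimensional spaces of polynomials. Differentiating $n-p$
times identifies it with ours. The isomorphism in (c) is given there by formulas with rational
coefficients, so it commutes with complex conjugation. By (b) and (c), we have $g_{z}\notin\Sigma$
exactly when the Gaudin operators have simple joint spectrum on $W_{\la}$.

\subsection{Example}\label{SS:example}
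Let $p=2$, and arrange the $2m$ variables on a circle. The relation
$[y_{1},y_{3}][y_{2},y_{4}]=[y_{1},y_{2}][y_{3},y_{4}]+[y_{1},y_{4}][y_{2},y_{3}]$ shows that
$S(m,2)$ is spanned by the products attached to noncrossing perfect matchings. There are $d(m,2)$
of these, so they form a basis. A reflection of the circle permutes this basis. Taking a
reflection that fixes two variables and counting symmetric matchings, we find that
$b_{m-1}(m,2)$ is $d((m-1)/2,2)$ for odd $m$ and is $0$ for even $m$. These are exactly the minimal
values of $N(g)$ for $p=2$ found in \cite{EG1}.

\section{A Morse Function on a Nilpotent Orbit}\label{S:orbit}

\subsection{}
Let $\Lambda_{\nu}\subset E\times E^{*}$ be the preimage of $\CM_{\nu}$. It is smooth and
irreducible of dimension $n^{2}+n$. The two lemmas below are close to the results of
\cite[Section 6]{Wi}. We include proofs in the form we need.

\begin{lemma}\label{L:orbit}
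For each $\nu$ there is a $G$-orbit $O_{\nu}\subset E$ such that $\Lambda_{\nu}$ is the set of all
solutions of \eqref{E:CM} with $e\in O_{\nu}$.
\end{lemma}

\begin{proof}
Let $O'$ be an orbit on which $Z$ is nilpotent. The solutions with $e\in O'$ form either the empty
set or a bundle over $O'$ of affine spaces of dimension $\dim E-\dim O'$. Such a bundle is
irreducible and locally closed of dimension $n^{2}+n$. It is therefore a dense open subset of one
of the $\Lambda_{\nu}$. Every point of $\Lambda_{\nu}$ lies in one of these bundles. Since two
dense open subsets meet, only one bundle occurs.
\end{proof}

\begin{lemma}\label{L:invariants}
On $\Lambda_{\nu}$ we have $\tr(XZ)=c(\nu)$. Furthermore, $Z^{k}v=0$ if and only if
$k\geq\nu_{1}$.
\end{lemma}

\begin{proof}
The group $\C^{\times}$ acts on the solutions by $(X,Z)\mapsto(sX,s^{-1}Z)$, and it preserves
$\CM_{\nu}$ because it is connected. By Theorem~\ref{T:CM}(a), each orbit in $\CM_{\nu}$ has a limit
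as $s\to0$. This limit is a fixed point, and it is one of the finitely many points over $x^{n}$.
The characteristic polynomial of $XZ$ is constant on orbits, so it takes finitely many values on
$\CM_{\nu}$. Hence it is constant. To compute it, let all ratios $z_{k}/z_{k+1}$ tend to $0$. The
matrix $XZ$ has off-diagonal entries $z_{a}/(z_{a}-z_{b})$ and diagonal entries $z_{a}\eta_{a}$.
Along a subsequence it tends to a triangular matrix with diagonal $c_{T}(1),\dots,c_{T}(n)$ for
some standard tableau $T$ of shape $\nu$. Thus $XZ$ has trace $c(\nu)$ and largest eigenvalue
$\nu_{1}-1$.

By Lemma~\ref{L:orbit}, the second claim can be tested at a solution lying over a fixed point.
Since $G$ acts freely, such a solution determines a grading $\C^{n}=\bigoplus V_{k}$ for which $Z$
has degree $1$, $X$ has degree $-1$, $v\in V_{0}$, and $w$ vanishes on $V_{k}$ for $k\neq0$. Let $K$
be the top degree. We have $ZX=XZ+1$ on $V_{k}$ for $k\neq0$. Also, the nonzero eigenvalues of $XZ$
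on $V_{k-1}$ are the nonzero eigenvalues of $ZX$ on $V_{k}$. Starting from $XZ=0$ on $V_{K}$,
descending induction shows that for $0\leq k\leq K$ the eigenvalues of $XZ$ on $V_{k}$ lie in
$[0,K-k]$ and include $K-k$. Starting from $ZX=0$ in the bottom degree, ascending induction shows
that they are negative for $k<0$. Therefore $K=\nu_{1}-1$, and $Z^{\nu_{1}}v=0$.

By \eqref{E:CM}, the span of the vectors $X^{i}Z^{l}v$ is stable under $X$ and $Z$. On the quotient
by this span we have $[Z,X]=1$, so the quotient is zero. Hence $V_{K}$ is spanned by the vectors
$X^{i}Z^{K+i}v$. These vanish for $i>0$, so $Z^{K}v\neq0$.
\end{proof}

\subsection{}
From now on put $O=O_{\la}$, $c=c(\la)$ and $D=\dim_{\C}O$. The stabilizer in $G$ of a point of $O$
is Zariski open in an affine space of matrices, so it is connected. By \eqref{E:CM} the trace
vanishes on its Lie algebra. There is therefore a regular function $f:O\to\C^{\times}$, unique up
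to a scalar, with
\[
f(\gamma e)=\det(\gamma)f(e)\qquad(\gamma\in G).
\]
Equation \eqref{E:CM} now says that $e$ is a critical point of the multivalued function
$\xi-\log f$ on $O$.

The orbit $O$ is stable under scaling $Z$ and under complex conjugation, because $\Lambda_{\la}$ is
stable under the corresponding operations. By uniqueness, $f(sZ,v)=s^{k}f(Z,v)$ for some integer
$k$. Differentiating at a critical point gives $k=\tr(XZ)=c$. By uniqueness again,
$\overline{f(\bar e)}$ is a scalar multiple of $f(e)$. The scalar has modulus one because
conjugation is an involution. Thus $|f(\bar e)|=|f(e)|$.

For $g\in B$, identify $\C^{n}$ with $\C[x]/(g)$ using the basis $1,x,\dots,x^{n-1}$. Let $X_{g}$ be
multiplication by $x$, let $w_{0}$ be the coefficient of $x^{n-1}$, and put
$\xi_{g}=(X_{g},w_{0})$. Our Morse function is
\[
h_{g}=\operatorname{Re}\xi_{g}-\log|f|\;:\;O\to\R.
\]
It satisfies $h_{\bar g}(\bar e)=h_{g}(e)$. For a critical point $y$ of $h_{g}$ put $u(y)=1/f(y)$.
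Since $\xi_{g}(y)=c+n$, the critical value is $c+n+\log|u(y)|$.

\begin{prop}\label{P:critical}
\begin{itemize}
\item[(a)] The critical points of $h_{g}$ correspond bijectively to the points of $\Wr^{-1}(g)$,
compatibly with complex conjugation. If $g\notin\Sigma$, they are nondegenerate of index $D$.
\item[(b)] Let $z(t)$ be a smooth path in $\widetilde B$ whose image in $B$ avoids $\Sigma$, and let
$y(t)$ be a continuous family of critical points. Then $\frac{d}{dt}\log u(y(t))$ is the eigenvalue
of
\begin{equation}\label{E:A}
A(t)=\sum_{a<b}\bigl((a\;b)-1\bigr)\frac{d}{dt}\log(z_{a}-z_{b})
\end{equation}
on the joint eigenvector in $W_{\la}$ that corresponds to $y(t)$.
\end{itemize}
\end{prop}

\begin{proof}
The map $\gamma_{z}:P\mapsto(P(z_{a})/g_{z}'(z_{a}))_{a}$ carries $\xi_{g_{z}}$ to
$\xi^{z}=(\diag(z),(1,\dots,1))$, by Lagrange interpolation. The bijection in (a) now follows from
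Theorem~\ref{T:CM} and Lemma~\ref{L:orbit}. The $G$-orbits of the points $\xi_{g}$ fill an open
subset $G\times B$ of $E^{*}$. Over this subset the projection $\Lambda_{\la}\to E^{*}$ is the
product of $G$ with the Wronski map, so it is \'etale over $\xi_{g}$ when $g\notin\Sigma$. The kernel
of its differential at $(y,\xi_{g})$ is the kernel of the Hessian of $\xi_{g}-\log f$ at $y$. Hence
$y$ is nondegenerate. It has index $D$ because $h_{g}$ is locally the real part of a holomorphic
function.

For (b), note that $\gamma_{z}y$ is a critical point of $\xi^{z}-\log f$. The differential of the
critical value with respect to $z$ is $\tr(Z\,dX)=\sum\eta_{a}\,dz_{a}$. This critical value is
$c+n+\log u(y)-\log\det\gamma_{z}$, and $\det\gamma_{z}=\pm\prod_{a<b}(z_{a}-z_{b})^{-1}$. The claim
follows from Theorem~\ref{T:CM}(b) and the identity
$\sum_{a}H_{a}\,dz_{a}=\sum_{a<b}(a\;b)\,d\log(z_{a}-z_{b})$.
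\end{proof}

\subsection{A Palais--Smale Estimate}
Let $G\times\C^{\times}$ act on $O$, with the second factor scaling $Z$. Fix Hermitian norms on $E$
and on the Lie algebra $\mathfrak a=\gl_{n}\oplus\C$. The derivative of $\xi_{g}-\log f$ along the
action is
\[
\theta_{g}(e)=\bigl([Z,X_{g}]+vw_{0}-1,\ \tr(X_{g}Z)-c\bigr)\in\mathfrak a^{*}.
\]
The proof of the following lemma is where we use that $\la$ is a rectangle.

\begin{lemma}\label{L:PS}
For every compact set $K\subset B$ there is an $\epsilon>0$ such that
\[
\{(g,e)\in K\times O\mid\|\theta_{g}(e)\|\leq\epsilon(1+\|e\|)\}
\]
is compact.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $(g_{k},e_{k})$ which leaves every compact subset of $K\times O$ and
satisfies $\|\theta_{g_{k}}(e_{k})\|/(1+\|e_{k}\|)\to0$. After passing to a subsequence,
$g_{k}\to g$, and either $\|e_{k}\|\to\infty$ or $e_{k}$ converges in $E$.

In the first case we may assume that $e_{k}/\|e_{k}\|$ converges to some $(Z,v)\neq0$. Then $Z$ is
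nilpotent and $[Z,X_{g}]+vw_{0}=0$. Change basis so that $X_{g}$ is diagonal and
$w_{0}=(1,\dots,1)$. The diagonal entries of the equation give $v=0$. Then $Z$ commutes with
$X_{g}$, so $Z$ is diagonal and hence zero. This is a contradiction.

In the second case let $e=(Z,v)$ be the limit. Then $Z$ is nilpotent and $(e,\xi_{g})$ solves
\eqref{E:CM}, so $e\in O_{\nu}$ for some $\nu$. We also have $\tr(X_{g}Z)=c$ and $Z^{m}v=0$. By
Lemma~\ref{L:invariants}, $c(\nu)=c(\la)$ and $\nu_{1}\leq m$. The inequality implies that
$\la=(m^{p})$ dominates $\nu$, and the equality then forces $\nu=\la$. Thus $e\in O$, which is again
a contradiction.
\end{proof}

\section{A Filtered Local System}\label{S:morse}

\subsection{}
Let $R=\F_{2}[q,q^{-1}]$. Let $\LL$ be the local system of free $R$-modules of rank one on $O$ whose
monodromy is $q^{k}$ along a loop on which $1/f$ has winding number $k$. For a regular value $r$ of
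$h_{g}$ define
\[
M_{g}^{r}=H_{D}\bigl(\{h_{g}\leq r\},\{h_{g}\leq r_{0}\};\LL\bigr),
\]
where $r_{0}$ is smaller than $r$ and than all critical values. We write $M_{g}$ for this module
when $r$ is larger than all critical values, and we put $\sM_{g}=M_{g}/(q-1)M_{g}$.

\begin{prop}\label{P:morse}
\begin{itemize}
\item[(a)] The modules $M^{r}_{g}$ do not depend on $r_{0}$. They form a local system on the open set
of pairs $(g,r)$ for which $r$ is a regular value of $h_{g}$. For fixed $g$ they form an increasing
filtration of $M_{g}$ by free direct summands, and $M_{g}$ is free of rank $d(m,p)$.
\item[(b)] Let $g\notin\Sigma$, and let $I$ be the set of critical points on one critical level.
Take $r_{-}$ slightly below this level and $r_{+}$ slightly above it. For $g'$ near $g$ there is a
decomposition of local systems
\[
M^{r_{+}}_{g'}/M^{r_{-}}_{g'}=\bigoplus_{y\in I}\LL_{y(g')},
\]
where $y(g')$ is the critical point of $h_{g'}$ near $y$. For a regular value $r$ between $r_{-}$
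and $r_{+}$, the submodule $M^{r}_{g'}/M^{r_{-}}_{g'}$ is the sum of the terms with
$h_{g'}(y(g'))<r$.
\item[(c)] Complex conjugation induces isomorphisms $\sM_{g}\to\sM_{\bar g}$ which are compatible
with parallel transport and with the filtrations. On the graded pieces they take the summand of
$y$ to the summand of $\bar y$.
\end{itemize}
\end{prop}

\begin{proof}
A time-dependent vector field on $O$ of the form $e\mapsto\alpha(t,e)e$, with $\alpha$ a bounded
smooth function into $\mathfrak a$, has a complete flow. Indeed, a trajectory has the form
$\gamma(t)e(0)$ with $\dot\gamma=\alpha\gamma$, and $\gamma(t)$ stays in a compact subset of
$G\times\C^{\times}$ for bounded $t$.

Away from the critical points, let $\alpha_{g}(e)\in\mathfrak a$ be the element of least norm on
which $\theta_{g}(e)$ takes the value $1$. Let $V_{g}$ be the vector field $\alpha_{g}(e)e$, so that
$V_{g}h_{g}=1$. By Lemma~\ref{L:PS}, outside any neighborhood of the critical points we have
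\begin{equation}\label{E:decay}
\|\alpha_{g}(e)\|\leq C/(1+\|e\|)
\end{equation}
for a constant $C$, locally uniformly in $g$. The lemma also shows that the critical locus is
proper over $B$, so the regular pairs $(g,r)$ form an open set.

By \eqref{E:decay}, the field $V_{g}$ becomes complete after it is cut off near the critical points.
The deformation and handle attachment theorems of Morse theory therefore hold for $h_{g}$. Next,
let $(g(t),r(t))$ be a smooth path of regular pairs. Then $|\partial_{t}h_{g(t)}(e)|=O(\|e\|)$. By
\eqref{E:decay}, the field
\[
\bigl(\dot r(t)-\partial_{t}h_{g(t)}\bigr)V_{g(t)},
\]
cut off outside a thin band around the level $h_{g(t)}=r(t)$, is also complete. Its flow carries the
sets $\{h_{g(t)}\leq r(t)\}$ to one another. This construction applies to several levels at once
and depends smoothly on parameters. Hence pairs of regular sublevel sets form locally trivial
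families, and their homology groups form local systems.

Suppose that $g\notin\Sigma$. By Proposition~\ref{P:critical}(a), passing a critical level attaches
one $D$-cell for each critical point on it. So the relative homology of any pair of regular
sublevel sets is free and concentrated in degree $D$. This proves (a) for $g\notin\Sigma$. It
follows for all $g$ by local constancy.

For (b), use the Morse lemma with parameters to choose small disjoint descending discs at the
points $y(g')$, varying continuously with $g'$. If $r_{-}$ is close enough to the critical level,
their boundaries lie in $\{h_{g'}\leq r_{-}\}$. The disc at $y(g')$ lies in the sublevel set of that
point and represents the cell attached there. Orientations play no role in characteristic two. The
discs therefore give the required decomposition.

Finally, by the universal coefficient theorem, setting $q=1$ gives homology with coefficients in
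$\F_{2}$. Part (c) now follows from the identity $h_{\bar g}(\bar e)=h_{g}(e)$.
\end{proof}

\section{Monodromy}\label{S:monodromy}

\subsection{The Hecke Relation}\label{SS:hecke}
The set of polynomials in $B$ with only real roots is contractible. We identify all the modules
$M_{g}$ over this set with a single module $M$, on which the braid group acts. Let $\tau_{k}$ be the
counterclockwise half twist of the $k$th and $(k+1)$st smallest roots. Put $L_{1}=1$ and
$L_{k+1}=\tau_{k}L_{k}\tau_{k}$. Thus $L_{k}$ moves the $k$th root once around all the smaller ones.
The elements $L_{k}$ commute with each other and with $\tau_{1}$, and $\tau_{k}$ commutes with $L_{l}$
for $l<k$.

All tableaux in this section are standard of shape $\la$. Let $T_{\row}$ and $T_{\col}$ be the
tableaux filled row by row and column by column. Call a sequence $\ell_{1}<\dots<\ell_{n}$ of real
numbers \emph{generic} if the sums $\sum_{k}c_{T}(k)\ell_{k}$ are distinct for distinct $T$. Consider
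the polynomial with roots $z_{k}=\exp(\rho\ell_{k})$. For large $\rho$ the operators $z_{k}H_{k}$ are
close to the $J_{k}$. The polynomial then lies outside $\Sigma$, and its critical points can be
labeled $y_{T}$ so that the eigenline of $y_{T}$ tends to $\C\be_{T}$.

\begin{lemma}\label{L:triangular}
Let $\ell$ be generic and let $\rho$ be sufficiently large.
\begin{itemize}
\item[(a)] The critical values are distinct. The lowest belongs to $T_{\row}$ and the highest to
$T_{\col}$.
\item[(b)] The braids $\tau_{1},L_{1},\dots,L_{n}$ preserve the filtration of $M$. On the graded piece
of $y_{T}$, the braid $\tau_{1}$ acts by $q^{(c_{T}(2)-1)/2}$ and $L_{k}$ acts by $q^{c_{T}(k)-k+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Regard $\rho$ as the parameter of a path. The operator \eqref{E:A} tends to
$\sum_{k}\ell_{k}(J_{k}-k+1)$, so Proposition~\ref{P:critical}(b) gives
\[
\log|u(y_{T})|=\rho\sum_{k}\ell_{k}\bigl(c_{T}(k)-k+1\bigr)+o(\rho).
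\]
Thus the gaps between the critical values tend to infinity. Summation by parts gives
\[
\sum_{k}\ell_{k}c_{T}(k)=\ell_{n}c-\sum_{k<n}(\ell_{k+1}-\ell_{k})\,c(T_{\leq k}),
\]
where $T_{\leq k}$ is the shape occupied by $1,\dots,k$. For each $k$ this shape is largest in the
dominance order for $T_{\row}$ and smallest for $T_{\col}$. This proves (a).

Represent $L_{k}$ by rotating $z_{k}$ about the origin through the angle $2\pi$. Represent $\tau_{1}$
by rotating $z_{1}$ and $z_{2}$ about their midpoint through the angle $\pi$. Along these loops,
$(z_{2}-z_{1})H_{2}$ and the operators $z_{l}H_{l}$ with $l\geq3$ tend uniformly to $J_{2},\dots,J_{n}$
as $\rho\to\infty$. So the loops avoid $\Sigma$. With the angle as parameter, the operator
\eqref{E:A} tends uniformly to $\sqrt{-1}\,(J_{k}-k+1)$ on the first loop and to
$\sqrt{-1}\,(J_{2}-1)$ on the second. The critical values therefore move by a bounded amount and
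never meet. Hence each $y_{T}$ returns to itself, and the filtration is preserved. For large $\rho$
the winding numbers of $u(y_{T})$ are $c_{T}(k)-k+1$ and $(c_{T}(2)-1)/2$. Now apply
Proposition~\ref{P:morse}(b).
\end{proof}

Let $\omega\in M$ generate the lowest nonzero step of a filtration as in Lemma~\ref{L:triangular}.
Let $\phi:M\to R$ be the projection onto the top graded piece of such a filtration, possibly for a
different choice of $\ell$.

\begin{prop}\label{P:hecke}
\begin{itemize}
\item[(a)] We have $(\tau_{k}-1)(\tau_{k}-q^{-1})=0$ on $M$ for all $k$.
\item[(b)] If $m\nmid k$, then $\tau_{k}\omega=\omega$. If $p\nmid k$, then $\phi\tau_{k}=q^{-1}\phi$.
\end{itemize}
\end{prop}

\begin{proof}
The commuting operators $L_{k}$ are triangular, and their diagonal entries distinguish the
tableaux. Over $\F_{2}(q)$ they are therefore simultaneously diagonalizable with one-dimensional
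eigenspaces. The operator $\tau_{1}$ commutes with them, so it is diagonal in the same basis. Its
eigenvalues are $1$ and $q^{-1}$, because $c_{T}(2)=\pm1$. All the $\tau_{k}$ are conjugate, so (a)
follows. In particular $\tau_{k}^{-1}=q+1-q\tau_{k}$.

If $m\nmid k$, then $k$ and $k+1$ are in the same row of $T_{\row}$. So $L_{k}$ and $L_{k+1}$ act on
$\omega$ by the same scalar $\alpha$. Put $\omega'=(\tau_{k}-1)\omega$. Using
$L_{k}\tau_{k}=\tau_{k}^{-1}L_{k+1}$, and working in characteristic two, we get
\[
L_{k}\omega'=\alpha(\tau_{k}^{-1}-1)\omega=q\alpha\,\omega'.
\]
For $l<k$ the operator $L_{l}$ acts on $\omega'$ by the same scalar as on $\omega$. If $\omega'\neq0$,
there is therefore a tableau $T$ which agrees with $T_{\row}$ on $1,\dots,k-1$ and has
$c_{T}(k)=c_{T_{\row}}(k)+1$. This is impossible, because two addable boxes of a partition have
contents differing by at least $2$. Thus $\omega'=0$.

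If $p\nmid k$, then $\phi L_{k}=\alpha\phi$ and $\phi L_{k+1}=q^{-2}\alpha\phi$ for some $\alpha$. The
functional $\phi'=\phi(\tau_{k}-q^{-1})$ satisfies $\phi'L_{k}=q^{-1}\alpha\phi'$. It vanishes by the
same argument.
\end{proof}

\subsection{A Spectral Gap}
The preceding results do not determine $M$ modulo $q-1$, since a representation can contain several
different lattices. To fix the lattice we construct a path along which one critical point rises
from the lowest level to the highest, and is never overtaken.

In this subsection we index the roots by the boxes of $\la$, and we let $\Sym_{n}$ permute the
boxes. A tableau $T$ defines a total order $<_{T}$ on the boxes. Consider the self-adjoint operator
\[
A_{T}=\sum_{a<_{T}b}c_{b}\,(a\;b)
\]
on $W_{\la}$. When the boxes are numbered by $T$, we have $A_{T}=\sum_{k}c_{T}(k)J_{k}$.

\begin{lemma}\label{L:gap}
When the boxes are numbered by $T$, the largest eigenvalue of $A_{T}$ is simple and has eigenvector
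$\be_{T}$. If $T'$ is obtained from $T$ by exchanging $k$ and $k+1$, then the largest eigenvalue of
$\kappa A_{T}+(1-\kappa)A_{T'}$ is simple for all $\kappa\in[0,1]$.
\end{lemma}

\begin{proof}
Number the boxes by $T$ and put $\Gamma=\sum_{a}c_{a}^{2}$. The eigenvalue of $A_{T}$ on $\be_{U}$ is
the integer
\[
\sum_{l}c_{T}(l)c_{U}(l)=\Gamma-\tfrac12\sum_{l}\bigl(c_{T}(l)-c_{U}(l)\bigr)^{2}.
\]
This proves the first claim. It also shows that $A_{T}\leq\Gamma-1+P$, where $P$ is the orthogonal
projection onto $\C\be_{T}$.

Let $s=(k\;\,k{+}1)$ and $r=c_{T}(k+1)-c_{T}(k)$. Then
\[
A_{T'}=A_{T}-rs=s\Bigl(\sum_{l}c_{T'}(l)J_{l}\Bigr)s.
\]
So $A_{T'}\leq\Gamma-1+P'$, where $P'$ is the projection onto $\C s\be_{T'}$. By \eqref{E:young},
\[
\langle A_{T'}\be_{T},\be_{T}\rangle=\Gamma-1
\qquad\text{and}\qquad
\langle s\be_{T'},\be_{T}\rangle\neq0.
\]
By symmetry we may assume that $\kappa\geq\frac12$. The first formula shows that the largest
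eigenvalue of $\kappa A_{T}+(1-\kappa)A_{T'}$ is at least $\Gamma-\frac12$. The operator
$Q=\kappa P+(1-\kappa)P'$ is positive semidefinite with trace $1$, and the second formula gives
$\langle Q\be_{T},\be_{T}\rangle>\frac12$. So the second largest eigenvalue of $Q$ is less than
$\frac12$. Since $\kappa A_{T}+(1-\kappa)A_{T'}\leq\Gamma-1+Q$, the min-max principle shows that the
second largest eigenvalue of the left side is less than $\Gamma-\frac12$.
\end{proof}

\begin{prop}\label{P:unit}
We can choose $\omega$ and $\phi$ so that $\phi(\beta\omega)$ is a unit of $R$ for some braid
$\beta$.
\end{prop}

\begin{proof}
For $0\leq t\leq n-1$ put
\[
\ell_{a}(t)=(n-t)\,\row(a)+(1+t)\,\col(a)+\epsilon_{a},\qquad 0<\epsilon_{a}<1.
\]
These numbers increase along rows and columns, and $\dot\ell_{a}=c_{a}$. Choose the $\epsilon_{a}$ so
that at most one pair of the $\ell_{a}(t)$ coincide at any time, and so that the increasing
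rearrangements of $\ell(0)$ and $\ell(n-1)$ are generic. Except at finitely many times, the order of
the $\ell_{a}(t)$ is $<_{T}$ for some tableau $T$. This tableau is $T_{\row}$ at $t=0$ and $T_{\col}$ at
$t=n-1$. At each coincidence it changes by an exchange of consecutive entries.

Choose smooth functions $\zeta_{a}(t)$ of modulus one which are equal to $1$ at both endpoints.
Require that $\zeta_{a}=-\zeta_{b}$ in a small neighborhood of each time at which
$\ell_{a}=\ell_{b}$. Put
\[
z_{a}(t)=\zeta_{a}(t)\exp\bigl(\rho\,\ell_{a}(t)\bigr).
\]
For large $\rho$ we have $|z_{a}-z_{b}|\geq\frac12\max(|z_{a}|,|z_{b}|)$. Hence, uniformly in $t$,
\[
\frac1\rho\,\frac{d}{dt}\log(z_{a}-z_{b})=\frac{c_{a}z_{a}-c_{b}z_{b}}{z_{a}-z_{b}}+O(1/\rho).
\]
In the chosen neighborhood of a time with $\ell_{a}=\ell_{b}$, the fraction on the right is a convex
combination of $c_{a}$ and $c_{b}$. Elsewhere it tends uniformly to the content of whichever of the
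two boxes has the larger value of $\ell$. Thus, up to a scalar and an error which tends to $0$
uniformly, $\rho^{-1}A(t)$ is one of the operators in Lemma~\ref{L:gap}.

Those operators form a compact set. So for large $\rho$ each $A(t)$ has an algebraically simple
eigenvalue whose real part exceeds that of all the others. This property survives a small $C^{1}$
perturbation of the path with fixed endpoints. We may therefore assume that the path avoids
$\Sigma$. Let $y(t)$ be the critical point which belongs to this eigenvalue. By
Proposition~\ref{P:critical}(b), for every other critical point $y'(t)$ the difference
$h(y'(t))-h(y(t))$ is strictly decreasing. By Lemmas~\ref{L:gap} and~\ref{L:triangular}(a), $y(t)$ is
the lowest critical point at the start of the path and the highest at the end. Define $\omega$ using
the initial point and $\phi$ using the final point.

There are finitely many exceptional times at which another critical point lies on the level of
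$y(t)$. At any other time, let $M^{-}\subset M^{+}$ be the steps of the filtration just below and
just above this level. We claim that the parallel transport of $\omega$ lies in $M^{+}$ and generates
$M^{+}/M^{-}$. This holds at the start. By Proposition~\ref{P:morse}(a) it persists between
exceptional times.

At an exceptional time we apply Proposition~\ref{P:morse}(b). Just before that time, the other
points of $I$ lie above $y$. So the image of $\omega$ in $M^{r_{+}}/M^{r_{-}}$ generates the summand
$\LL_{y}$. Just after it, the other points of $I$ lie below $y$. Then $M^{+}=M^{r_{+}}$, and
$M^{-}/M^{r_{-}}$ is the sum of the other summands. This proves the claim. At the end of the path the
claim says that $\phi(\beta\omega)$ is a unit, where $\beta$ is the braid traced by the path.
\end{proof}

\subsection{Identification with the Specht Module}
By Proposition~\ref{P:hecke}(a) we have $\tau_{k}^{2}=1$ on $\sM=M/(q-1)M$. So the braid group acts on
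$\sM$ through $\Sym_{n}$. Fix $\omega$ and $\phi$ as in Proposition~\ref{P:unit}, and use the same
letters for their reductions.

\begin{theorem}\label{T:specht}
The $\Sym_{n}$-module $\sM$ is generated by $\omega$ and is isomorphic to $S(p,m)$.
\end{theorem}

\begin{proof}
Let $s_{k}=(k\;\,k{+}1)$, and consider the Young subgroups
\[
\Sym_{\row}=\langle s_{k}\mid m\nmid k\rangle,\qquad\Sym_{\col}=\langle s_{k}\mid p\nmid k\rangle.
\]
Let $\pi$ be the shortest element of a double coset $\Sym_{\col}\pi\Sym_{\row}$, and let $\tau_{\pi}$ be
its positive braid lift. Suppose that $\Sym_{\col}\cap\pi\Sym_{\row}\pi^{-1}$ is nontrivial. By
Kilmoyer's theorem \cite[Section 2.1]{GP} there are $s_{k}\in\Sym_{\col}$ and $s_{l}\in\Sym_{\row}$ with
$s_{k}\pi=\pi s_{l}$. Then $\tau_{k}\tau_{\pi}=\tau_{\pi}\tau_{l}$. Proposition~\ref{P:hecke}(b) gives
$q^{-1}\phi(\tau_{\pi}\omega)=\phi(\tau_{\pi}\omega)$ in $R$, so $\phi(\tau_{\pi}\omega)=0$.

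The double cosets correspond to $m\times p$ matrices of nonnegative integers with row sums $p$ and
column sums $m$. The intersection above is trivial only when every entry is $1$. Let
$\Sym_{\col}\pi_{0}\Sym_{\row}$ be the corresponding double coset.

Now set $q=1$. The function $\pi\mapsto\phi(\pi\omega)$ from $\Sym_{n}$ to $\F_{2}$ is constant on
double cosets, and it is nonzero by Proposition~\ref{P:unit}. It is therefore the characteristic
function of $\Sym_{\col}\pi_{0}\Sym_{\row}$. Consider the homomorphism
\[
\sM\to\F_{2}[\Sym_{n}/\Sym_{\col}],\qquad
\mu\mapsto\sum_{\pi\Sym_{\col}}\phi(\pi^{-1}\mu)\,\pi\Sym_{\col},
\]
to the module of tabloids of shape $(p^{m})$. It sends $\omega$ to the sum of the $\Sym_{\row}$-orbit
of the tabloid $\pi_{0}^{-1}\Sym_{\col}$. Each row of this tabloid meets each orbit of $\Sym_{\row}$ on
$\{1,\dots,n\}$ once, so the sum is a polytabloid. Thus the submodule generated by $\omega$ maps onto
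$S(p,m)$. Since $\dim\sM=d(m,p)=\dim S(p,m)$, both assertions follow.
\end{proof}

\section{Real Points in a Fiber}\label{S:real}

\subsection{}
We can now prove the first inequality in \eqref{E:bound}.

\begin{theorem}\label{T:bound}
Let $g$ be a nonzero real polynomial of degree at most $n$ which has $j$ conjugate pairs of nonreal
roots, counted with multiplicity. Then $N(g)\geq b_{j}(m,p)$.
\end{theorem}

\begin{proof}
Pure braids act trivially on $\sM$. So parallel transport in $\widetilde B$ gives isomorphisms
$\iota_{z}:\sM\to\sM_{g_{z}}$ which satisfy $\iota_{\pi z}=\iota_{z}\pi^{-1}$ for $\pi\in\Sym_{n}$. Let
$\mathsf c$ denote the maps of Proposition~\ref{P:morse}(c). The automorphism
$\iota_{\bar z}^{-1}\,\mathsf c\,\iota_{z}$ of $\sM$ does not depend on $z$, since $\widetilde B$ is
connected. Replacing $z$ by $\pi z$ shows that it commutes with $\Sym_{n}$. At the real point used to
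define $\omega$ it preserves the filtration, so it fixes the only nonzero vector $\omega$ of the
lowest step. By Theorem~\ref{T:specht} it is the identity.

Suppose first that $g=g_{z}\in B\setminus\Sigma$. Then $\bar z=\sigma z$ for a product $\sigma$ of $j$
disjoint transpositions. Hence $\mathsf c\,\iota_{z}=\iota_{\bar z}=\iota_{z}\sigma$. Therefore
$\mathsf c$ acts on $\sM_{g}$ as $\sigma_{j}$ acts on $S(p,m)$.

On the other hand, $\mathsf c$ preserves the filtration of $\sM_{g}$. The associated graded space has
a basis indexed by $\Wr^{-1}(g)$, which $\mathsf c$ permutes by complex conjugation. On that space the
rank of $1+\mathsf c$ is the number of conjugate pairs of nonreal points in the fiber. The rank of a
filtered map is at least the rank of its associated graded map. By \eqref{E:bj} we obtain
\[
N(g)\geq d(m,p)-2\rk(1+\mathsf c)=b_{j}(m,p).
\]

An arbitrary $g$ is a limit in $\PP^{n}$ of real polynomials in $B\setminus\Sigma$ with the same value
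of $j$. If $\deg g<n$, we place the missing roots far out on the real line. After passing to a
subsequence, the real points of the approximating fibers converge to real points of $\Wr^{-1}(g)$.
The number of points which converge to a given point is at most its multiplicity. The inequality
therefore holds for $g$.
\end{proof}

\begin{remark}\label{R:character}
The integral Specht lattice, restricted to $\langle\sigma_{j}\rangle$, is a direct sum of $a_{+}$
trivial modules, $a_{-}$ sign modules and a free module. Then $b_{j}(m,p)=a_{+}+a_{-}$, whereas
$\chi^{\la}(\sigma_{j})=a_{+}-a_{-}$. This gives the second inequality in \eqref{E:bound}.
\end{remark}

\section{Involutions on Rectangular Specht Modules}\label{S:specht}

\subsection{}
It remains to prove \eqref{E:positive}.

\begin{theorem}\label{T:positive}
If $m$ is odd, then $b_{j}(m,p)\geq d(\lceil m/3\rceil-1,p)$ for all $0\leq j\leq n/2$.
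\end{theorem}

Throughout this section $m\geq3$ is odd and $\sigma=\sigma_{j}$. The number $n-2j$ of variables fixed
by $\sigma$ has the same parity as $p$. We treat the cases $n-2j\geq p$ and $n-2j<p$ in
Propositions~\ref{P:many} and~\ref{P:few}. Since $d(s,p)$ is a nondecreasing function of $s$, these
two propositions imply the theorem.

In both cases we construct $\sigma$-invariant elements of $S(m,p)$ and detect them by
$\sigma$-invariant linear maps. Such maps vanish on the image of $1+\sigma$. We write
$\varepsilon_{1},\dots,\varepsilon_{p}$ for the standard basis of $\F_{2}^{p}$.

\subsection{Many Fixed Variables}
We begin with three columns.

\begin{lemma}\label{L:three}
Let $0\leq k\leq p$ and $a=p-k$. Divide $3p$ vector variables into lists $u=(u_{1},\dots,u_{k})$,
$u'=(u'_{1},\dots,u'_{k})$ and $y=(y_{1},\dots,y_{p+2a})$. There is an element $\Phi(u,u',y)$ of
$S(3,p)$ such that
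\[
\Phi(u,u',y)=\Phi(u',u,y)\qquad\text{and}\qquad\Phi(u,u,y)\neq0.
\]
\end{lemma}

\begin{proof}
For disjoint subsets $I,I'$ of $\{1,\dots,p+2a\}$ of equal size, let $\Omega_{I,I'}$ be the
$I\times I'$ matrix whose $(i,i')$ entry is $1$ if $i<i'$ and $0$ otherwise. Define
\[
\Phi=\sum_{I,I'}\det(\Omega_{I,I'})\,[u,y_{I}]\,[u',y_{I'}]\,[y_{(I\cup I')^{c}}],
\]
where the sum is over ordered pairs of disjoint subsets of size $a$.

If $a=0$, the first property is clear. Otherwise, exchanging $u$ and $u'$ replaces the coefficient
$\det\Omega_{I,I'}$ by $\det\Omega_{I',I}$. The transpose of $\Omega_{I',I}$ is the sum of
$\Omega_{I,I'}$ and the matrix with all entries equal to $1$. The latter has rank one, so over
$\F_{2}$
\[
\det\Omega_{I,I'}+\det\Omega_{I',I}
=\sum_{i\in I,\ i'\in I'}\det\Omega_{I\setminus i,\,I'\setminus i'}.
\]
Substitute this into $\Phi(u,u',y)+\Phi(u',u,y)$. Collect the terms with fixed
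$I_{0}=I\setminus i$, fixed $I_{0}'=I'\setminus i'$ and fixed $i$. Their sum is a multiple of
\[
\sum_{i'\in K}[u',y_{I_{0}'},y_{i'}]\,[y_{K\setminus i'}],
\qquad K=(I_{0}\cup I_{0}'\cup\{i\})^{c}.
\]
Since $|K|=p+1$, Cramer's rule gives $\sum_{i'\in K}[y_{K\setminus i'}]\,y_{i'}=0$. So each of these
sums vanishes, and $\Phi$ is symmetric in $u$ and $u'$.

Now evaluate $\Phi$ at $u=u'=(\varepsilon_{a+1},\dots,\varepsilon_{p})$ and
\[
y=(\varepsilon_{1},\varepsilon_{1},\varepsilon_{1},\ \dots,\
\varepsilon_{a},\varepsilon_{a},\varepsilon_{a},\ \varepsilon_{a+1},\dots,\varepsilon_{p}).
\]
The product of the three brackets is nonzero exactly when each of $I$ and $I'$ contains one index
from each of the $a$ triples. In that case $\Omega_{I,I'}$ is triangular. Its determinant is $1$
exactly when, in every triple, the index in $I$ precedes the index in $I'$. The value of $\Phi$ is
therefore $3^{a}=1$.
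\end{proof}

\begin{prop}\label{P:many}
If $n-2j\geq p$, then $b_{j}(m,p)\geq d(s,p)\,d(b,p)$ for some integers $s,b\geq0$ with $2s+b=m-3$.
In particular, $\max(s,b)\geq\lceil m/3\rceil-1$.
\end{prop}

\begin{proof}
We have $j\leq(m-1)p/2$. So we can write $j=sp+k$ with $0\leq s\leq(m-3)/2$ and $0\leq k\leq p$. Put
$b=m-3-2s$. Divide the variables into two lists $U,U'$ of length $sp$, a list $Y$ of length $bp$, and
lists $u,u',y$ as in Lemma~\ref{L:three}. We may assume that $\sigma$ exchanges $U$ with $U'$,
exchanges $u$ with $u'$, and fixes the other variables.

Let $F_{1}$ and $F_{2}$ run over bases of $S(s,p)$ and $S(b,p)$. The elements
\[
F_{1}(U)\,F_{1}(U')\,F_{2}(Y)\,\Phi(u,u',y)
\]
of $S(m,p)$ are $\sigma$-invariant. The substitution $U'=U$, $u'=u$ kills the image of $1+\sigma$. It
sends these elements to the polynomials $F_{1}(U)^{2}F_{2}(Y)\Phi(u,u,y)$. These are linearly
independent, because squaring is an injective $\F_{2}$-linear map.
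\end{proof}

\subsection{Few Fixed Variables}

\begin{prop}\label{P:few}
If $n-2j<p$, then $b_{j}(m,p)\geq d((m-1)/2,\,p)$.
\end{prop}

\begin{proof}
Put $s=(m-1)/2$ and write $n-2j=p-2k$, so that $j=sp+k$. Divide the variables into two lists $U,U'$
of length $sp$ and a list $y=(y_{1},\dots,y_{p})$. We may assume that $\sigma$ exchanges $U$ with $U'$,
exchanges $y_{2i-1}$ with $y_{2i}$ for $1\leq i\leq k$, and fixes the other variables. For
$F\in S(s,p)$ the element
\[
\widehat F=F(U)\,F(U')\,[y_{1},\dots,y_{p}]
\]
of $S(m,p)$ is $\sigma$-invariant. We will construct $\sigma$-invariant functionals $\psi$ on $S(m,p)$
for which the maps $F\mapsto\psi(\widehat F)$ are linear and have no common nonzero zero. It will
follow that, as $F$ runs over a basis, the elements $\widehat F$ are linearly independent modulo
the image of $1+\sigma$.

Consider the planes $\langle\varepsilon_{2i-1},\varepsilon_{2i}\rangle$ for $1\leq i\leq k$ and the
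vectors $\varepsilon_{l}$ for $l>2k$. Choose an assignment of $2s$ variables of $U$ to each plane and
$s$ variables of $U$ to each vector. Assign the variables of $U'$ in the same way. Assign $y_{2i-1}$
and $y_{2i}$ to the $i$th plane, and assign $y_{l}$ to $\varepsilon_{l}$ for $l>2k$. Now restrict each
variable to its plane, or set it equal to its vector. Each determinant becomes either zero or a
product of $2\times2$ determinants, one from each plane. We obtain a $\sigma$-equivariant linear map
\[
S(m,p)\to S(m,2)^{\otimes k}.
\]
In the same way $F(U)$ specializes to an element $F^{\circ}$ of $S(s,2)^{\otimes k}$. If $F\neq0$, then
$F^{\circ}\neq0$ for some assignment: take one which is compatible with a monomial of $F$.

Order the $2m$ variables of the $i$th plane as follows. First take those from $U$, then $y_{2i-1}$ and
$y_{2i}$, and then those from $U'$ in the reverse order. The involution $\sigma$ reverses this order.
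So it permutes the basis of $S(m,2)^{\otimes k}$ given by noncrossing matchings, as in
Section~\ref{SS:example}.

Let $\mu$ be an element of the corresponding basis of $S(s,2)^{\otimes k}$. Multiply $\mu$ on $U$, its
mirror image on $U'$, and the brackets $[y_{2i-1},y_{2i}]$. The result is a basis element fixed by
$\sigma$. Taking its coefficient defines a $\sigma$-invariant functional $\psi$ on $S(m,p)$. The value
$\psi(\widehat F)$ is the square of the coefficient of $\mu$ in $F^{\circ}$. Over $\F_{2}$ it is
therefore equal to that coefficient. As $\mu$ and the assignment vary, we obtain the required
functionals.
\end{proof}

\subsection{Surjectivity}
We can now settle the problem stated in the introduction.

\begin{theorem}\label{T:main}
The real Wronski map $\Gr(p,m+p)(\R)\to\PP^{mp}(\R)$ is surjective if and only if $m$ and $p$ are not
both even. If $m$ is odd, then every nonzero real polynomial $g$ of degree at most $mp$ satisfies
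\[
N(g)\geq d(\lceil m/3\rceil-1,\,p).
\]
If $p$ is odd, the same bound holds with $m$ and $p$ exchanged.
\end{theorem}

\begin{proof}
The bounds follow from Theorems~\ref{T:bound} and~\ref{T:positive} together with \eqref{E:bj}. They
are positive, so the map is surjective when $m$ or $p$ is odd. It is not surjective when $m$ and $p$
are both even, by \cite{EG2}.
\end{proof}

For odd $m=p$ tending to infinity, the hook length formula gives $\log d(m,m)\sim m^{2}\log m$ and
$\log d(\lceil m/3\rceil-1,m)\sim\frac13m^{2}\log m$. Thus $N(g)\geq d(m,m)^{1/3-o(1)}$, uniformly in
$g$. We do not know whether the bound of Theorem~\ref{T:bound} is attained for all $m$, $p$ and $j$.

\begin{thebibliography}{MTV2}

\bibitem[BL]{BL}
T.~Brazelton and J.~Levinson, \emph{Twisted $\mathbb{A}^{1}$-degrees and Wronski maps}, preprint
(2026), arXiv:2610.23816.

\bibitem[EH]{EH}
D.~Eisenbud and J.~Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent.
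Math. \textbf{74} (1983), 371--418.

\bibitem[EG1]{EG1}
A.~Eremenko and A.~Gabrielov, \emph{Degrees of real Wronski maps}, Discrete Comput. Geom.
\textbf{28} (2002), 331--347.

\bibitem[EG2]{EG2}
A.~Eremenko and A.~Gabrielov, \emph{Pole placement by static output feedback for generic linear
systems}, SIAM J. Control Optim. \textbf{41} (2002), 303--312.

\bibitem[GP]{GP}
M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras},
Oxford University Press, 2000.

\bibitem[Gr]{Gr}
M.~Grinberg, \emph{Morse groups in symmetric spaces corresponding to the symmetric group}, Selecta
Math. (N.S.) \textbf{5} (1999), 303--323.

\bibitem[HSZ]{HSZ}
N.~Hein, F.~Sottile and I.~Zelenko, \emph{A congruence modulo four in real Schubert calculus},
J.~Reine Angew. Math. \textbf{714} (2016), 151--174.

\bibitem[Ja]{Ja}
G.~D. James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Math.,
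vol.~682, Springer, 1978.

\bibitem[LP]{LP}
J.~Levinson and K.~Purbhoo, \emph{A topological proof of the Shapiro--Shapiro conjecture}, Invent.
Math. \textbf{226} (2021), 521--578.

\bibitem[MT]{MT}
E.~Mukhin and V.~Tarasov, \emph{Lower bounds for numbers of real solutions in problems of Schubert
calculus}, Acta Math. \textbf{217} (2016), 177--193.

\bibitem[MTV1]{MTV1}
E.~Mukhin, V.~Tarasov and A.~Varchenko, \emph{The B. and M. Shapiro conjecture in real algebraic
geometry and the Bethe ansatz}, Ann. of Math. (2) \textbf{170} (2009), 863--881.

\bibitem[MTV2]{MTV2}
E.~Mukhin, V.~Tarasov and A.~Varchenko, \emph{KZ characteristic variety as the zero set of classical
Calogero--Moser Hamiltonians}, SIGMA \textbf{8} (2012), Paper 072.

\bibitem[OV]{OV}
A.~Okounkov and A.~Vershik, \emph{A new approach to representation theory of symmetric groups},
Selecta Math. (N.S.) \textbf{2} (1996), 581--605.

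\bibitem[Wi]{Wi}
G.~Wilson, \emph{Collisions of Calogero--Moser particles and an adelic Grassmannian}, Invent. Math.
\textbf{133} (1998), 1--41.

\end{thebibliography}

\end{document}
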